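\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fr}{\mathfrak r}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\acts}{\curvearrowright}
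\newcommand{\Gss}{G_{\mathrm{ss}}}
\renewcommand{\qedsymbol}{$\blacksquare$}

\begin{document}

\title{Local spectral gap in perfect Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a countable dense subgroup of an arbitrary connected Lie group $G$, and suppose that the image of $\Gamma$ in each simple quotient of $G$ has algebraic entries. We prove that the translation action $\Gamma\acts G$ has local spectral gap if and only if the Lie algebra of $G$ is perfect. This extends a theorem of Boutonnet, Ioana and Salehi Golsefidy from simple groups to the largest possible class of connected Lie groups, with no arithmetic condition in the radical. For arbitrary dense subgroups of perfect groups, we show that local spectral gap is decided in the semisimple quotient, and factor by factor when this quotient is compact. We also show that local spectral gap is equivalent to a uniform form of restricted spectral gap.
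\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and motivation}
Let $G$ be a locally compact second countable group with a left Haar measure, and let $\Gamma<G$ be a countable dense subgroup. The left translation action $\Gamma\acts G$ is ergodic. Boutonnet, Ioana and Salehi Golsefidy \cite{BISG17} introduced the following quantitative form of this fact, which is the usual spectral gap when $G$ is compact.

\begin{definition}
Let $B\subset G$ be a relatively compact measurable set with non-empty interior. The action $\Gamma\acts G$ has \emph{local spectral gap} if there are a finite set $S\subset\Gamma$ and $\kappa>0$ such that
\begin{equation}\label{lsg}
\|F-m_B(F)\|_{2,B}^2\leqslant\kappa\sum_{\gamma\in S}\|\gamma\cdot F-F\|_{2,B}^2
\quad\text{for all }F\in L^2_{\rm loc}(G).
\end{equation}
Here $(\gamma\cdot F)(x)=F(\gamma^{-1}x)$, the number $m_B(F)$ is the mean of $F$ over $B$, and $\|\cdot\|_{2,B}$ is the norm of $L^2(B)$. The choice of $B$ is immaterial \cite[Propositions 2.2 and 2.3]{BISG17}.
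\end{definition}

Bourgain and Gamburd \cite{BG08,BG12} proved spectral gap for dense subgroups of $\SU(d)$ with algebraic entries, and Benoist and de Saxc\'e \cite{BdS16} treated all compact simple Lie groups. The main theorem of \cite{BISG17} establishes local spectral gap whenever $G$ is a connected simple Lie group and $\Ad(\Gamma)$ has algebraic entries in some basis.

Three later works go beyond simple groups. Boutonnet and Ioana \cite{BI20}, building on Lindenstrauss and Varj\'u \cite{LV16}, proved local spectral gap in $\SO(d)\ltimes\R^d$, $d\geqslant3$, as soon as the rotation parts have spectral gap. Their proof uses the amenability of this group. He and de Saxc\'e extended the theorem of \cite{BdS16} to compact semisimple groups \cite[Theorem 1.4]{HdS21}. They also remarked, without giving a precise statement or a proof, that the result of \cite{BISG17} can be generalized to perfect Lie groups. Finally, Golsefidy, Mallahi-Karai and Mohammadi \cite{GMM24} showed that spectral gap passes from two compact simple groups to their product when the two groups are not locally isomorphic.

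\subsection{Main results}
We use the following notation throughout.

\smallskip
\noindent{\bf Notation.} Let $G$ be a connected Lie group with Lie algebra $\fg$ and let $\fr$ be the solvable radical of $\fg$. We call $G$ \emph{perfect} if $[\fg,\fg]=\fg$. Decompose $\fg/\fr=\fg_1\oplus\dots\oplus\fg_m$ into simple ideals. Let $G_i<\operatorname{GL}(\fg_i)$ be the connected adjoint group of $\fg_i$. The adjoint action gives a surjective homomorphism from $G$ onto $\Gss:=G_1\times\dots\times G_m$. A subgroup of $G$ is \emph{algebraic modulo the radical} if, for every $i$, its image in $G_i$ has algebraic entries in some basis of $\fg_i$.

\begin{main}[local spectral gap]\label{A}
Let $G$ be a connected Lie group and let $\Gamma<G$ be a countable dense subgroup which is algebraic modulo the radical.

Then $\Gamma\acts G$ has local spectral gap if and only if $G$ is perfect.
\end{main}

For simple $G$ this is \cite[Theorem A]{BISG17}. Theorem \ref{A} also covers all semisimple groups, the special affine groups $\SL_d(\R)\ltimes\R^d$ for $d\geqslant2$, the Poincar\'e group, and the Jacobi groups. In the affine case only the linear parts of the elements of $\Gamma$ need to be algebraic. Their translation parts are arbitrary, subject to density.

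The next result has no arithmetic hypothesis.

\begin{main}[reduction to quotients]\label{B}
Let $G$ be a connected Lie group and let $\Gamma<G$ be any countable dense subgroup.
\begin{enumerate}
\item The action $\Gamma\acts G$ has local spectral gap if and only if $G$ is perfect and $\Gamma\acts\Gss$ has local spectral gap.
\item If $\Gss$ is compact, then $\Gamma\acts\Gss$ has spectral gap if and only if $\Gamma\acts G_i$ has spectral gap for every $i$.
\end{enumerate}
\end{main}

Part (1) contains the result of \cite{BI20} on translation actions. In part (2) the factors may be isomorphic, a case not covered by \cite{GMM24}; compare the disjointness problem of Dodds and Furman \cite{DF25}. On the other hand, \cite{GMM24} is quantitative and allows $p$-adic factors.

Our third result describes averaging operators in the presence of local spectral gap.

\begin{main}[uniform restricted spectral gap]\label{C}
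Let $\Gamma$ be a countable dense subgroup of a locally compact second countable group $G$. The following are equivalent.
\begin{enumerate}
\item The action $\Gamma\acts G$ has local spectral gap.
\item For every compactly supported probability density $\varphi$ on $G$, every open set $U\supset\supp\varphi$ and every $\eta>0$, there is a finitely supported probability measure $\mu$ on $\Gamma\cap U$ such that
\[\|\mu*F-\varphi*F\|_2\leqslant\eta\|F\|_2\quad\text{for all }F\in L^2(G).\]
\end{enumerate}
\end{main}

Convolution by $\varphi$ is a compact operator from $L^2(B)$ to $L^2(G)$ for every compact set $B$. Thus, in the perfect case of Theorem \ref{A}, one obtains the restricted spectral gap of \cite[Theorem B]{BISG17} with a single measure that works for all $B$. Unlike the measure in that theorem, ours need not be uniform on its support.

\begin{remark}
The statement one would most like is that \emph{every} countable dense subgroup of a connected perfect Lie group has local spectral gap. We do not prove this. It contains the spectral gap conjecture for compact simple groups, which to our knowledge is open even for almost every pair in $\SU(2)$; see \cite{PS26}. Theorem \ref{B} reduces the general statement to semisimple groups, and reduces the case where $\Gss$ is compact to that conjecture. We do not know whether Theorem \ref{B}(2) holds without compactness.
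\end{remark}

\subsection{Applications}
Theorem \ref{A} weakens the hypothesis of \cite[Theorem A]{BISG17} for simple groups as well.

\begin{mcor}\label{D}
Let $\Gamma$ be a countable dense subgroup of a connected simple Lie group $G$. Let $H<G$ be a closed connected non-solvable subgroup. Assume that $\Gamma$ contains a dense subgroup $\Lambda$ of $H$ which is algebraic modulo the radical of $H$.

Then $\Gamma\acts G$ has local spectral gap.
\end{mcor}

We also settle the Banach--Ruziewicz problem for the pairs in Theorem \ref{A}.

\begin{mcor}\label{E}
Let $\Gamma<G$ be as in Theorem \ref{A}. The following are equivalent.
\begin{enumerate}
\item $G$ is perfect.
\item The action $\Gamma\acts G$ is strongly ergodic.
\item Every $\Gamma$-invariant finitely additive measure with values in $[0,\infty)$, defined on the relatively compact measurable subsets of $G$, is a multiple of Haar measure.
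\end{enumerate}
\end{mcor}

\subsection{On the proof of Theorem \ref{A}}
We use $\ell^2$-flattening only in simple groups, and only through a theorem of \cite{BISG17} (Theorem \ref{box} below). The rest of the proof has three parts.

\smallskip
\noindent{\bf One factor.} We construct measures which have restricted spectral gap on one factor $G_i$ and are supported near the identity in \emph{all} factors. Ping-pong at another place and the pigeonhole principle are used as in \cite{SGV12,BY13,BISG17}. An averaging argument in the style of Powers \cite{Po75} makes the rate of escape from subgroups exceed the volume growth of the whole product.

\smallskip
\noindent{\bf Products.} This is the main new step. We view an almost invariant function on $G'\times G''$ as a Hilbert--Schmidt operator $T$. We apply the gap on $G'$ to $(TT^*)^{1/2}$, and the gap on $G''$ to operators $T^*aT$, where $a$ translates by about one wavelength. Comparing the two shows that the function is almost invariant under commutators of that size. As $G'$ is perfect, it cannot oscillate at high frequency.

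\smallskip
\noindent{\bf The radical.} We remove one abelian normal subgroup at a time by Fourier analysis. Subtracting two frequencies in the same orbit is an idea of \cite{LV16}, also used in \cite{BI20}. It gives nothing for central subgroups, where we use commutators instead.

\subsection{Organization of the paper}
Section \ref{prelim} contains preliminaries and the proof of Theorem \ref{C}. Sections \ref{factor}, \ref{products} and \ref{radical} carry out the three parts above. The remaining results are deduced in Section \ref{end}.

\section{Preliminaries}\label{prelim}

\subsection{Terminology}
We write $|B|$ for left Haar measure and $\lambda$ for the left regular representation, so that $\lambda(\mu)F=\mu*F$. The image of $\mu$ under inversion is $\check\mu$. For operators, $\|\cdot\|$, $\|\cdot\|_2$ and $\|\cdot\|_1$ are the operator, Hilbert--Schmidt and trace norms.

For sequences in $L^2_{\rm loc}(G)$, we write $F_n\approx F_n'$ if $\|F_n-F'_n\|_{2,K}\to0$ for every compact $K$. A sequence is \emph{almost invariant} if it is bounded in each $L^2(K)$ and $\gamma\cdot F_n\approx F_n$ for all $\gamma\in\Gamma$. It is \emph{trivial} if $F_n\approx c_n$ for some constants $c_n$. The action is \emph{strongly ergodic} if every almost invariant sequence of indicator functions is trivial.

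\subsection{Almost invariant sequences}
We need the following result.

\begin{theorem}[{\cite[Theorem 7.1]{BISG17}}]\label{equiv}
For a countable dense subgroup $\Gamma$ of a locally compact second countable group $G$, local spectral gap is equivalent to each of the properties (2) and (3) in Corollary \ref{E}.
\end{theorem}

\begin{lemma}\label{seq}
The following are equivalent.
\begin{enumerate}
\item The action $\Gamma\acts G$ has local spectral gap.
\item Every almost invariant sequence is trivial.
\item If $(F_n)$ is almost invariant, $\|F_n\|_\infty\leqslant1$ and $F_n\to0$ weak$^*$, then $F_n\approx0$.
\end{enumerate}
Consequently, local spectral gap passes from $G$ to its quotient groups.
\end{lemma}

\begin{proof}
Clearly (1) implies (2), and (2) implies (3). Assume (3) and let $({\bf 1}_{A_n})$ be almost invariant. Any weak$^*$ limit point is $\Gamma$-invariant, hence a constant $c$. Along the corresponding subsequence, (3) gives ${\bf 1}_{A_n}\approx c$. Thus the action is strongly ergodic, and Theorem \ref{equiv} gives (1). For the last assertion, lift almost invariant sequences from the quotient.
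\end{proof}

\subsection{Proof of Theorem \ref{C}}
Assume (1). Let $W$ be a relatively compact open neighborhood of $1$. Let $\omega_W$ be the density of $xy^{-1}$, where $x$ and $y$ are independent and uniform on $W$.

\smallskip
\noindent{\bf Claim.} There are finitely supported probability measures $\mu_k$ on $\Gamma\cap WW^{-1}$ with $\|\lambda(\mu_k)-\lambda(\omega_W)\|\to0$.

\smallskip
\noindent{\it Proof of the claim.} Enumerate $\Gamma$ starting with $1$, and let $\gamma_x$ be the first element such that $x\in\gamma_xW$. The map $x\mapsto\gamma_x$ takes finitely many values on each compact set. For $F\in L^2(W)$, apply \eqref{lsg} with $B=W$ to the function $x\mapsto F(\gamma_x^{-1}x)$. We obtain a finite symmetric set $T\subset\Gamma$ and $\kappa'>0$, independent of $F$, such that
\[\|F-m_W(F)\|_{2,W}^2\leqslant\kappa'\sum_{t\in T}\|t\cdot F-F\|_{2,W\cap tW}^2 .\]
The sum equals $2\langle DF,F\rangle$, where $D=\sum_{t\in T}{\bf 1}_{W\cap tW}(1-\lambda(t))$ acts on $L^2(W)$. Hence $M=1-D/(2|T|)$ is a positive contraction, and $M^k$ converges in norm to the projection $E$ onto the constants.

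We can write $M^k$ as a finite sum $\sum_\gamma c_{k,\gamma}\lambda(\gamma)$, where the functions $c_{k,\gamma}\geqslant0$ vanish off $W\cap\gamma W$ and sum to ${\bf 1}_W$. Put $\mu_k(\gamma)=|W|^{-1}\int c_{k,\gamma}$. The formula $(JF)(x,y)=|W|^{-1/2}F(xy)$ defines an isometry $J:L^2(G)\to L^2(W)\otimes L^2(G)$. Integrating first in $y$ gives
\[J^*(M^k\otimes1)J=\lambda(\mu_k),\qquad J^*(E\otimes1)J=\lambda(\omega_W).\]
The claim follows.\hfill$\square$

\smallskip
Let $Z\subset U$ be a compact neighborhood of $\supp\varphi$. Choose $W$ so small that $ZWW^{-1}\subset U$ and $\|\varphi*\omega_W-\varphi\|_1<\eta/3$. Since translation is continuous in $L^1(G)$, there is a finitely supported probability measure $\nu$ on $\Gamma\cap Z$ with $\|\nu*\omega_W-\varphi*\omega_W\|_1<\eta/3$. Then $\mu=\nu*\mu_k$ satisfies (2) for large $k$.

Conversely, assume (2). Let $(F_n)$ be as in Lemma \ref{seq}(3), let $\chi\in C_c(G)$, and put $f_n=\chi F_n$. Then $f_n\to0$ weakly and
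\begin{equation}\label{cutoff}
\limsup_n\|\gamma\cdot f_n-f_n\|_2\leqslant\|\gamma\cdot\chi-\chi\|_2\quad\text{for }\gamma\in\Gamma.
\end{equation}
Choose a neighborhood $U$ of $1$ on which the right side is at most $\eta$, and take $\varphi,\mu$ as in (2). By compactness $\|\varphi*f_n\|_2\to0$. Hence $\limsup_n\|f_n\|_2\leqslant\eta+\eta\|\chi\|_2$. As $\eta$ and $\chi$ are arbitrary, $F_n\approx0$.\hfill$\blacksquare$

\section{Restricted spectral gap along a factor}\label{factor}

In this section and the next, $L=G_1\times\dots\times G_m$ is a product of connected simple Lie groups with trivial center, and $\Gamma<L$ is a countable dense subgroup. In this section $G$ is one of the factors and $p:L\to G$ is the projection.

\begin{definition}
We say that $\Gamma$ has \emph{restricted spectral gap along $G$} if the following holds. For every neighborhood $U$ of $1$ in $L$, every compact $B\subset G$ and every $r>0$, there are a finitely supported probability measure $\mu$ on $\Gamma\cap U$ and a finite dimensional space $V\subset L^2(B)$ such that $\|p(\mu)*F\|_2\leqslant r\|F\|_2$ for all $F\in L^2(B)\ominus V$.
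\end{definition}

\begin{theorem}\label{along}
The group $\Gamma$ has restricted spectral gap along $G$ in each of the following cases:
\begin{enumerate}
\item $\Ad(p(\Gamma))$ has algebraic entries in some basis of $\fg$;
\item $L$ is compact and $\Gamma\acts G$ has spectral gap.
\end{enumerate}
\end{theorem}

The group $\Gamma$ contains a finitely generated dense subgroup of $L$ \cite[Corollary 2.5]{BrG03}. In case (2) we add to its generators a finite set witnessing the gap. So we may assume that $\Gamma$ is finitely generated.

We first treat case (1). Use the given basis to identify $G$ with a subgroup of $\operatorname{GL}_d(\R)$. For $Y\subset G$, let $Y^{(\delta)}$ be its $\delta$-neighborhood in $G$ for the Hilbert--Schmidt distance.

\begin{theorem}[{\cite[Theorem 6.7]{BISG17}}]\label{box}
Given a compact set $B\subset G$ and $d_1,d_2>0$, there are $c,\varepsilon_0>0$ with the following property. Let $0<\varepsilon<\varepsilon_0$ and let $\mu$ be a symmetric probability measure supported on $\{1\}^{(\varepsilon)}$. Suppose that for all small enough $\delta$ and all proper closed connected subgroups $H<G$,
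\[\mu^{*2n}(H^{(\delta)})\leqslant\delta^{d_1},\quad\text{where }n=\Big\lfloor d_2\frac{\log(1/\delta)}{\log(1/\varepsilon)}\Big\rfloor.\]
Then $\|\mu*F\|_2\leqslant\varepsilon^c\|F\|_2$ on the orthogonal complement of a finite dimensional subspace of $L^2(B)$.
\end{theorem}

\subsection{Escape from subgroups}
The entries of $p(\Gamma)$ lie in a number field $k\subset\R$. The Zariski closure $\mathbb G$ of $p(\Gamma)$ is a connected semisimple $k$-group. Let $\cA\subset M_d(k)$ be the $k$-span of $p(\Gamma)$. Left multiplication gives a representation of $\mathbb G$ on the exterior algebra $\bigwedge\cA$. Over a finite extension $k'$ of $k$, decompose it into absolutely irreducible summands, and let $V_1,\dots,V_s$ be the non-trivial ones. Put
\[\Omega=\bigsqcup_i\mathbb P(V_i(k')),\]
and let $\sigma$ be the permutation representation of $\Gamma$ on $\ell^2(\Omega)$.

\begin{lemma}\label{line}
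If $E\subset p(\Gamma)$ generates a proper unital subalgebra $\mathcal B$ of $\cA$, then $E$ fixes a point of $\Omega$.
\end{lemma}

\begin{proof}
The subspace $\mathcal B$ is invariant under left multiplication by $E$. It is not invariant under $p(\Gamma)$, since $1\in\mathcal B$. Thus a vector spanning $\bigwedge^{\dim\mathcal B}\mathcal B$ has a non-zero component in some $V_i$. The line through this component is fixed by $E$.
\end{proof}

\begin{lemma}\label{powers}
For every neighborhood $U$ of $1$ in $L$ and every $r>0$, there is a finitely supported symmetric probability measure $\nu$ on $\Gamma\cap U$ with $\|\sigma(\nu)\|\leqslant r$.
\end{lemma}

\begin{proof}
It suffices to treat one summand $V=V_i$, without requiring symmetry. Indeed, we can start with a smaller $U$, let $\nu'$ be the convolution of the $s$ resulting measures, and take $\nu=\check\nu'*\nu'$. Let $q=\dim V$ and let $\rho:\Gamma\to\SL(V)$ be the representation.

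The set $p(\Gamma\cap U)$ is dense in an open subset of $G$, hence Zariski dense in $\mathbb G$. So $\rho(\Gamma\cap U)$ is infinite. Its entries lie in a finitely generated subring of $k'$, which is discrete in a finite product of completions of $k'$. It is therefore unbounded over some completion $\mathbb K$. Choose $g_n\in\Gamma\cap U$ and scalars $c_n\to0$ in $\mathbb K$ such that $c_n\rho(g_n)\to b\neq0$. Then $\det b=0$, so $W^-=\ker b$ and $W^+=\operatorname{im}b$ are proper subspaces of $V\otimes\mathbb K$.

Given $M$, we choose $h_1,\dots,h_M\in\Gamma\cap U$ such that any $q$ of the spaces $h_jW^+$ have zero intersection, and likewise for the spaces $h_j^{-1}W^-$. This is done inductively. We require the new space to contain none of the finitely many non-zero intersections of the earlier ones. Each requirement is Zariski open, and non-empty by irreducibility.

By compactness, there are open neighborhoods $N^\pm$ of $\mathbb P(W^\pm)$ such that every point of $\mathbb P(V\otimes\mathbb K)$ lies in fewer than $q$ of the sets $h_jN^+$ and in fewer than $q$ of the sets $h_j^{-1}N^-$. For large $n$, the element $g=g_n$ maps the complement of $N^-$ into $N^+$. On $\ell^2(\mathbb P(V(k')))$ we thus have
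\[\sigma(g)=\sigma(g){\bf 1}_{N^-}+{\bf 1}_{N^+}\sigma(g)(1-{\bf 1}_{N^-}).\]
Put $\alpha=\frac1M\sum_j\delta_{h_j}$. By convexity,
\[\|{\bf 1}_{N^-}\sigma(\alpha)\xi\|^2\leqslant\frac1M\sum_j\|{\bf 1}_{h_j^{-1}N^-}\xi\|^2\leqslant\frac qM\|\xi\|^2.\]
Similarly $\|\sigma(\alpha){\bf 1}_{N^+}\|^2=\|{\bf 1}_{N^+}\sigma(\check\alpha)\|^2\leqslant q/M$. Hence $\alpha*\delta_g*\alpha$ acts with norm at most $2\sqrt{q/M}$. This measure is supported on $U^3$, and both $U$ and $M$ are arbitrary.
\end{proof}

\subsection{Neighborhoods of subgroups}
The next lemma is a variant of \cite[Proposition 3.9]{BISG17} which needs only linear algebra.

\begin{lemma}\label{dioph}
For every finite set $T\subset p(\Gamma)$ there is $C>0$ such that, for all $n\geqslant1$ and all proper closed connected $H<G$, the set $E=T^n\cap H^{(e^{-Cn})}$ fixes a point of $\Omega$.
\end{lemma}

\begin{proof}
Let $\fh$ be the Lie algebra of $H$, or any line in $\fg$ if $H$ is trivial. Let $P$ be the orthogonal projection onto $\fh$, and put $\theta(a)=\|(1-P)aP\|$ for $a\in M_d(\R)$. This seminorm vanishes on $H$ and satisfies $\theta(ab)\leqslant\theta(a)\|b\|+\|a\|\theta(b)$.

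Fix a $k$-basis $a_1,\dots,a_D$ of $\cA$. Since $\cA$ acts irreducibly on $\fg$ and Grassmannians are compact, $\max_i\theta(a_i)\geqslant c$ for some $c>0$ independent of $H$. The constants $C_1,C_2,C_3$ below are independent of $H$, $n$ and $C$.

Suppose that $E$ generates $\cA$. Then $\cA$ has a basis $b_1,\dots,b_D$ made of products of at most $D$ elements of $E$, and $\theta(b_j)\leqslant e^{(C_1-C)n}$. Write $b_j=\sum_it_{ij}a_i$. In the basis $(a_i)$, left multiplication by the elements of $T$ is given by finitely many matrices over $k$. Hence the $t_{ij}$ have a common denominator at most $e^{C_2n}$, and all their conjugates are bounded by $e^{C_2n}$. Taking the norm from $k$ to $\mathbb Q$ gives an exponential lower bound for $|\det(t_{ij})|$. Cramer's rule now yields $\theta(a_i)\leqslant e^{(C_3-C)n}$ for all $i$, which is impossible if $C$ is large. So Lemma \ref{line} applies.
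\end{proof}

\subsection{Proof of Theorem \ref{along}(1)}
Give $L$ a left invariant Riemannian metric. Its volume growth is at most exponential. So there is $C_0$ such that, for every integer $\ell\geqslant1$, the ball of radius $\ell$ about $1$ can be partitioned into at most $e^{C_0\ell}$ sets of diameter at most $e^{-2\ell}$. By Lemma \ref{powers}, choose $\nu$ supported in the unit ball with $\|\sigma(\nu)\|\leqslant e^{-C_0-1}$. Let $C$ be given by Lemma \ref{dioph} for $T=p(\supp\nu)$.

Some set of the partition has $\nu^{*\ell}$-measure at least $e^{-C_0\ell}$. Let $\beta$ be the normalized restriction of $\nu^{*\ell}$ to this set, and put $\mu=\check\beta*\beta$. Then $\mu$ is symmetric, it is supported in the ball of radius $e^{-2\ell}$, and $\mu\leqslant e^{2C_0\ell}\nu^{*2\ell}$. For $x\in\Omega$ and $n\geqslant1$ we get
\[\mu^{*2n}(\operatorname{Stab}(x))\leqslant e^{4C_0\ell n}\langle\sigma(\nu)^{4\ell n}\delta_x,\delta_x\rangle\leqslant e^{-4\ell n}.\]

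Put $\varepsilon=e^{-\ell}$. For large $\ell$ we have $\supp\mu\subset U$ and $\supp p(\mu)\subset\{1\}^{(\varepsilon)}$. Given $\delta$, let $n=\lfloor\log(1/\delta)/(4C\ell)\rfloor$. The measure $p(\mu)^{*2n}$ is supported on $T^{4\ell n}$, and $\delta\leqslant e^{-4C\ell n}$. For small $\delta$, Lemma \ref{dioph} therefore gives
\[p(\mu)^{*2n}(H^{(\delta)})\leqslant e^{-4\ell n}\leqslant\delta^{1/(2C)}\]
for every proper closed connected $H$. Theorem \ref{box} applies with $d_1=1/(2C)$ and $d_2=1/(4C)$, which do not depend on $\ell$. It remains to take $\ell$ so large that $\varepsilon<\varepsilon_0$ and $\varepsilon^c\leqslant r$.\hfill$\blacksquare$

\subsection{Proof of Theorem \ref{along}(2)}
Let $\nu$ be a finitely supported symmetric probability measure whose support generates $\Gamma$, with $\nu(1)\geqslant1/2$. Let $\tau$ be a unitary representation of $L$ on a finite dimensional space $V$.

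\smallskip
\noindent{\bf Claim.} The positive contraction $((\lambda\circ p)\otimes\tau)(\nu)$ has essential norm less than $1$.

\smallskip
\noindent{\it Proof of the claim.} Otherwise there are weakly null, almost $\Gamma$-invariant unit vectors $f_n\in L^2(G)\otimes V$. Let $K_n$ be the operator on $L^2(G)$ with kernel $\langle f_n(x),f_n(y)\rangle_V$. It is positive, has trace $1$ and has rank at most $\dim V$. Thus $\|K_n\|_2^2\geqslant1/\dim V$.

The $K_n$ are almost $\Gamma$-invariant for the conjugation representation of $G$ on Hilbert--Schmidt operators, which is a multiple of $\lambda$. By spectral gap, $\|K_n-\bar K_n\|_2\to0$, where $\bar K_n$ is the average of the $G$-conjugates of $K_n$. For $\pi\in\widehat G$, let $t_{n,\pi}$ be the squared norm of the $\pi$-isotypic part of $f_n$. On the $\pi$-isotypic subspace, $\bar K_n$ has trace $t_{n,\pi}$, and its eigenvalues have multiplicity at least $\dim\pi$. Hence
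\[\|\bar K_n\|_2^2\leqslant\|\bar K_n\|\leqslant\sup_\pi\frac{t_{n,\pi}}{\dim\pi}.\]
This tends to $0$, because $t_{n,\pi}\to0$ for each $\pi$ and $G$ has finitely many irreducible representations of each dimension. This is a contradiction.\hfill$\square$

\smallskip
By the claim, if $\varphi$ is a matrix coefficient of $\tau$, then the essential norm of $\sum_\gamma\varphi(\gamma)\nu^{*n}(\gamma)\lambda(p(\gamma))$ tends to $0$. By the Peter--Weyl theorem the same holds for every $\varphi\in C(L)$. Take $\varphi\geqslant0$ non-zero and supported in $U$. Since $\nu^{*n}$ converges weakly to the Haar probability measure of $L$, the total mass of $\varphi\,\nu^{*n}$ has a positive limit. For large $n$, the normalization of $\varphi\,\nu^{*n}$ is the required measure.\hfill$\blacksquare$

\section{Products of simple groups}\label{products}

The goal of this section is the following theorem.

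\begin{theorem}\label{product}
If $\Gamma$ has restricted spectral gap along every simple factor of $L$, then $\Gamma\acts L$ has local spectral gap.
\end{theorem}

\subsection{Tight sequences}
Let $G$ be a product of some of the factors of $L$, and let $\cH$ be a separable Hilbert space. The group $\Gamma$ acts on $L^2(G)\otimes\cH$ by translation in the first variable.

\begin{definition}
A bounded sequence $f_n\in L^2(G)\otimes\cH$ is \emph{admissible} if the $f_n$ are supported in a common compact subset of $G$ and
\[\omega(\gamma):=\limsup_n\|\gamma\cdot f_n-f_n\|\longrightarrow0\quad\text{as $\gamma\in\Gamma$ tends to $1$ in $L$}.\]
It is \emph{tight} if for every $\eta>0$ there is a finite rank projection $P$ on $L^2(G)$ with $\limsup_n\|f_n-(P\otimes1)f_n\|\leqslant\eta$. We call $G$ \emph{good} if every admissible sequence, for every $\cH$, is tight.
\end{definition}

Since $\|(\lambda(g)-1)P\|\to0$ as $g\to1$, a tight sequence satisfies
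\begin{equation}\label{tight1}
\lim_{g\to1}\limsup_n\|g\cdot f_n-f_n\|=0.
\end{equation}
For the same reason, if $\cH=\bigoplus_j\cH_j$ and $g_{n,j}\to1$ as $n\to\infty$, uniformly in $j$, then the components of a tight sequence satisfy
\begin{equation}\label{tight2}
\sum_j\|g_{n,j}\cdot f_{n,j}-f_{n,j}\|^2\longrightarrow0.
\end{equation}

\begin{lemma}\label{simplegood}
If $\Gamma$ has restricted spectral gap along a simple factor $G$, then $G$ is good.
\end{lemma}

\begin{proof}
Let $(f_n)$ be admissible and supported in $B$, with $\|f_n\|\leqslant1$. Choose $U$ with $\omega\leqslant\eta$ on $\Gamma\cap U$, and take $\mu$ corresponding to $U$, $B$ and $r=\eta$. Then $A={\bf 1}_B\lambda(p(\mu)){\bf 1}_B$ is within $\eta$ of a finite rank operator $A_0$, and $\limsup_n\|f_n-(A\otimes1)f_n\|\leqslant\eta$. If $P$ projects onto the range of $A_0$, then $\limsup_n\|f_n-(P\otimes1)f_n\|\leqslant2\eta$.
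\end{proof}

We will apply these notions to Hilbert--Schmidt operators on $L^2(G)\otimes\cH$. Such an operator has a kernel on $G\times G$. In the coordinates $(x,x^{-1}y)$, conjugation by $\lambda(g)\otimes1$ becomes translation of the first variable. So it makes sense for a sequence of operators to be admissible or tight. We will also use the Powers--St\o rmer inequality \cite{PS70}, in the form
\begin{equation}\label{PS}
\big\||S|-|T|\big\|_2^2\leqslant\|S^*S-T^*T\|_1\leqslant(\|S\|_2+\|T\|_2)\|S-T\|_2.
\end{equation}

\subsection{Passing to a product}

\begin{proposition}\label{twogood}
Let $G'$ and $G''$ be products of disjoint sets of factors of $L$. If both are good, then $G'\times G''$ is good.
\end{proposition}

\begin{proof}
Let $f_n\in L^2(G')\otimes\cK$ be admissible for $G'\times G''$, where $\cK=L^2(G'')\otimes\cH$. We may take $\cH=\ell^2$. By symmetry, it suffices to show that $(f_n)$ is tight in the variable $G'$, since the tensor product of two finite rank projections has finite rank. Suppose that it is not. Below, $C$ denotes constants depending only on the groups and on the norms and supports of the $f_n$.

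\smallskip
\noindent{\bf Step 1. Decomposition by frequency.}
Let $\Delta=\nabla^*\nabla$ be the Laplacian of a left invariant Riemannian metric on $G'$. Let $\psi_0$ be the Fourier transform of an even smooth probability density supported in $[-1/2,1/2]$. Then $\psi_0>0$ on $[0,2]$. Put $\psi(s)=s^2\psi_0(s)$. For $f\in L^2(G')\otimes\cK$ and $j\geqslant0$, define
\[D_jf=\psi(2^{-j}\sqrt\Delta)f,\qquad E_jf=2^{-j}\nabla\psi_0(2^{-j}\sqrt\Delta)f.\]
The $D_j$ commute with left translations. The spectral theorem gives
\begin{equation}\label{LP}
D_j=2^{-j}\nabla^*E_j,\qquad
\sum_j\big(\|D_jf\|^2+4^{-j}\|\nabla D_jf\|^2+\|E_jf\|^2\big)\leqslant C\|f\|^2.
\end{equation}
By finite propagation speed for the wave equation \cite{CGT82}, $D_j$ enlarges supports by distance at most $1$. So all the functions $f_{n,j}=D_jf_n$ are supported in a common compact set.

We have $\|{\bf 1}_{[2^J,\infty)}(\sqrt\Delta)f\|^2\leqslant C\sum_{j\geqslant J}\|D_jf\|^2$. By Rellich's theorem, ${\bf 1}_{[0,2^J)}(\sqrt\Delta){\bf 1}_B$ is a compact operator on $L^2(G')$ for compact $B$. Since $(f_n)$ is not tight, we may pass to a subsequence such that
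\begin{equation}\label{mass}
\sum_{j\geqslant n}\|f_{n,j}\|^2\geqslant c_0>0\quad\text{for all }n.
\end{equation}

View $f_{n,j}$ as the kernel of a Hilbert--Schmidt operator $T_{n,j}:\cK\to L^2(G')$. Let
\[T_n=\bigoplus_{j\geqslant n}T_{n,j}:\ell^2(\cK)\to\ell^2(L^2(G')),\]
with zero blocks for $j<n$. For $\gamma\in\Gamma$, let $u_\gamma$ and $v_\gamma$ be the translation operators on $\ell^2(L^2(G'))$ and $\ell^2(\cK)$. By \eqref{LP},
\begin{equation}\label{Tinv}
\|T_n\|_2\leqslant C,\qquad\limsup_n\|u_\gamma T_nv_\gamma^*-T_n\|_2\leqslant C\omega(\gamma).
\end{equation}

For $X$ in the Lie algebra $\fg'$ of $G'$, define the unitary
\[a_X=\bigoplus_j\lambda(\exp(2^{-j}X)).\]
Write $gX$ for the adjoint action of $g\in L$. Then $u_\gamma a_Xu_\gamma^*=a_{\gamma X}$. For $F$ supported in a fixed compact set and $h,h'$ near $1$, we have $\|h\cdot F-h'\cdot F\|\leqslant C\,d(h,h')\|\nabla F\|$. Also, $\exp(tX)\exp(tY)$ is within $O(t^2)$ of $\exp(t(X+Y))$. Hence \eqref{LP} gives, for all $X,Y\in\fg'$,
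\begin{equation}\label{lip}
\begin{gathered}
\limsup_n\|(a_X-a_Y)T_n\|_2\leqslant C|X-Y|,\\
\lim_n\|(a_Xa_Y-a_{X+Y})T_n\|_2=0.
\end{gathered}
\end{equation}

\smallskip
\noindent{\bf Step 2. Using that $G'$ is good.}
The operators $R_n=|T_n^*|$ are block diagonal. By \eqref{PS} and \eqref{Tinv}, they form an admissible sequence for $G'$, hence a tight one. Their blocks vanish for $j<n$, so \eqref{tight2} gives
\begin{equation}\label{comm}
\|a_XR_n-R_na_X\|_2\longrightarrow0\quad\text{for every }X\in\fg'.
\end{equation}

\smallskip
\noindent{\bf Step 3. Using that $G''$ is good.}
Fix $X\in\fg'$. For $z\in\{\pm1,\pm i\}$, put $S_{n,z}=(a_X+z)T_n$. By \eqref{Tinv} and \eqref{lip},
\[\limsup_n\|u_\gamma S_{n,z}v_\gamma^*-S_{n,z}\|_2\leqslant C\omega(\gamma)+C|\gamma X-X|.\]
By \eqref{PS}, the sequence $(|S_{n,z}|)_n$ is admissible for $G''$, hence tight. Put
\[\Phi_n(X)=T_n^*a_XT_n=\frac14\sum_zz\,|S_{n,z}|^2.\]
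It follows from \eqref{tight1} that
\begin{equation}\label{second}
\limsup_n\|v_\gamma\Phi_n(X)v_\gamma^*-\Phi_n(X)\|_1\longrightarrow0
\end{equation}
as the $G''$-component of $\gamma$ tends to $1$, whatever the other components do.

On the other hand,
\[v_\gamma\Phi_n(X)v_\gamma^*=(u_\gamma T_nv_\gamma^*)^*\,a_{\gamma X}\,(u_\gamma T_nv_\gamma^*).\]
So for any $g\in G'$, \eqref{Tinv} and \eqref{lip} give
\[\limsup_n\|v_\gamma\Phi_n(X)v_\gamma^*-\Phi_n(gX)\|_1\leqslant C\omega(\gamma)+C|\gamma X-gX|.\]
Given $\eta>0$, choose an open neighborhood $U$ of $1$ in $L$ with $\omega\leqslant\eta$ on $\Gamma\cap U$. Regard $G'$ as a subgroup of $L$ and let $g\in G'\cap U$. By density we may let $\gamma\to g$ in $L$. Using \eqref{second}, we obtain
\begin{equation}\label{key}
\limsup_n\|\Phi_n(gX)-\Phi_n(X)\|_1\leqslant C\eta
\quad\text{for all }g\in G'\cap U,\ X\in\fg'.
\end{equation}
The essential point is that this bound does not depend on $X$.

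\smallskip
\noindent{\bf Step 4. Invariance at the scale of the wavelength.}
Put $b=a_{gX}-a_X$, with $g,X$ as in \eqref{key}. The polar decomposition of $T_n$ shows that $\|R_nbR_n\|_1\leqslant\|T_n^*bT_n\|_1$. Using \eqref{comm},
\[\|bT_n\|_2^2=\tr(R_nb^*bR_n)=\tr(b^*R_nbR_n)+o(1),\]
and the last trace has modulus at most $2\|T_n^*bT_n\|_1$. By \eqref{key}, we get $\limsup_n\|bT_n\|_2^2\leqslant C\eta$.

Define $N(Y)=\limsup_n\|(a_Y-1)T_n\|_2$. By \eqref{lip}, $N$ is subadditive and $N(gX-X)\leqslant C\sqrt\eta$. The span of the spaces $(\Ad(g)-1)\fg'$, for $g\in G'\cap U$, contains $[\fg',\fg']=\fg'$. Hence every $Y\in\fg'$ is a sum of at most $\dim\fg'$ vectors of the form $gX-X$, and $N(Y)\leqslant C\sqrt\eta$. As $\eta$ is arbitrary, $N$ vanishes identically.

\smallskip
\noindent{\bf Step 5. Conclusion.}
Fix a smooth compactly supported probability density $\varphi$ on $\fg'$. For $M\geqslant1$ put
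\[f'_{n,j}=\int\varphi(Y)\,\exp(2^{-j}MY)\cdot f_{n,j}\,\mathrm dY.\]
By Step 4 and dominated convergence, $\sum_{j\geqslant n}\|f'_{n,j}-f_{n,j}\|^2\to0$.

For large $n$ and $j\geqslant n$, the function $f'_{n,j}$ is the left convolution of $f_{n,j}$ by a smooth density whose derivatives along a fixed basis of right invariant vector fields have $L^1$-norm at most $C2^j/M$. On a fixed compact set these vector fields control the gradient. Thus $\|\nabla f'_{n,j}\|\leqslant C2^jM^{-1}\|f_{n,j}\|$, and \eqref{LP} gives
\[\Big|\sum_{j\geqslant n}\langle f_{n,j},f'_{n,j}\rangle\Big|
=\Big|\sum_{j\geqslant n}2^{-j}\langle E_jf_n,\nabla f'_{n,j}\rangle\Big|\leqslant\frac CM.\]
Comparing with \eqref{mass}, we get $c_0\leqslant C/M$ for every $M$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{product}]
By Lemma \ref{simplegood}, Proposition \ref{twogood} and induction, $L$ is good. Let $(F_n)$ be as in Lemma \ref{seq}(3) and let $\chi\in C_c(L)$. By \eqref{cutoff}, the sequence $(\chi F_n)$ is admissible, hence tight. It is also weakly null, so it tends to $0$ in norm. Thus $F_n\approx0$.
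\end{proof}

\section{Abelian extensions}\label{radical}

\begin{theorem}\label{extension}
Let $\Gamma$ be a countable dense subgroup of a connected perfect Lie group $G$. Let $A$ be a closed normal subgroup such that either
\begin{enumerate}
\item $A$ is central, or
\item $A$ is a vector group on which $G$ acts irreducibly and non-trivially.
\end{enumerate}
If $\Gamma\acts G/A$ has local spectral gap, then so does $\Gamma\acts G$.
\end{theorem}

Put $Q=G/A$. Fix a Borel section $s:Q\to G$ which sends compact sets to relatively compact sets. The map $(q,a)\mapsto s(q)a$ identifies the Haar measures of $Q\times A$ and $G$. The coordinate $\alpha(x)=s(xA)^{-1}x\in A$ is bounded on compact sets. For a character $\xi\in\widehat A$, put
\[\cH_\xi=\{F\in L^2_{\rm loc}(G):F(xa)=\xi(a)F(x)\text{ for }a\in A\}.\]

\subsection{Functions with a single frequency}

\begin{lemma}\label{single}
For any characters $\xi_n$, every almost invariant sequence $F_n\in\cH_{\xi_n}$ is trivial.
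\end{lemma}

\begin{proof}
We may pass to subsequences freely. The functions $|F_n|$ form an almost invariant sequence on $Q$, so we may assume $|F_n|\approx c$. If $c=0$ we are done. Otherwise $F_n\approx cu_n$, where $u_n\in\cH_{\xi_n}$ is almost invariant and $|u_n|=1$.

Write $u^k(x)=u(xk)$. Right translation by a bounded sequence $(k_n)$ preserves almost invariance and the relation $\approx$. Moreover $u_n^{k}\in\cH_{k\xi_n}$, where $(k\xi)(a)=\xi(k^{-1}ak)$. Products and complex conjugates of almost invariant sequences of modulus one are almost invariant.

\smallskip
\noindent{\bf Case 1.} $A$ is central.

For any bounded sequence $(k_n)$, the functions $u_n^{k_n}\overline{u_n}$ are defined on $Q$ and almost invariant. Hence $u_n^{k_n}\approx c_nu_n$ for some scalars of modulus one. Scalars commute, so $u_n^{[k_n,l_n]}\approx u_n$ for any two bounded sequences.

Since $\fg$ is perfect, there are $g_1,\dots,g_r\in G$ with $\sum_i(\Ad(g_i)-1)\fg=\fg$. The map $(X_i)\mapsto\prod_i[g_i,\exp X_i]$ is then a submersion at $0$. As $G$ is connected, each element of a given compact set is a product of a bounded number of commutators of bounded elements. Therefore $u_n^{k_n}\approx u_n$ for every bounded sequence $(k_n)$. It follows that $\int_{K\times K}|u_n(x)-u_n(y)|^2\to0$ for every compact $K$, so $(u_n)$ is trivial.

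\smallskip
\noindent{\bf Case 2.} $A$ is a non-trivial irreducible module.

Write $\widehat A$ additively and give it a norm. Suppose first that $\xi_n\to0$. Then $u_n\approx u_n\cdot\overline{\xi_n\circ\alpha}$, and the latter functions are defined on $Q$. So $(u_n)$ is trivial.

It remains to rule out $\inf_n|\xi_n|>0$. Let $O$ be a compact connected neighborhood of $1$ in $G$. Since $G$ fixes no non-zero vector of $\widehat A$, there is $c>0$ with $\max_{k\in O}|k\xi-\xi|\geqslant c|\xi|$ for all $\xi$. By connectedness we can choose $k_n\in O$ such that $\zeta_n=k_n\xi_n-\xi_n$ has constant positive norm. We may assume $\zeta_n\to\zeta\neq0$. Then
\[w_n=u_n^{k_n}\,\overline{u_n}\cdot\big((\zeta-\zeta_n)\circ\alpha\big)\]
is an almost invariant sequence of modulus one in $\cH_\zeta$.

We finish with the usual argument that coboundaries are closed under strong ergodicity (compare \cite{Sc80}). The function $w_n\overline{w_l}$ is defined on $Q$. By local spectral gap, its distance to the constants in $L^2_{\rm loc}$ tends to $0$ as $n,l\to\infty$. So a subsequence of $(w_n)$, multiplied by suitable scalars of modulus one, is Cauchy in $L^2_{\rm loc}(G)$. Its limit lies in $\cH_\zeta$, has modulus one, and is $\Gamma$-invariant. By density it is constant, which contradicts $\zeta\neq0$.
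\end{proof}

\subsection{Proof of Theorem \ref{extension}}
Fix compact neighborhoods of the identity $K\subset Q$ and $Z\subset A$. Normalize the Haar measures so that $|K|=|Z|=1$. For $F\in\cH_\xi$ put
\begin{align*}
\mathcal N(F)&=\int_K|F(s(q))|^2\,\mathrm dq,\\
\mathcal D(F)&=\int_{K\times K\times Z}|F(s(q))-F(s(q')z)|^2\,\mathrm dq\,\mathrm dq'\,\mathrm dz.
\end{align*}
Note that $\mathcal D(F)\leqslant4\mathcal N(F)$.

\smallskip
\noindent{\bf Claim.} There are a finite set $S\subset\Gamma$ and $\kappa>0$ such that, for all $\xi$ and all $F\in\cH_\xi$,
\begin{equation}\label{uniform}
\mathcal D(F)\leqslant\mathcal N(F)+\kappa\sum_{\gamma\in S}\mathcal N(\gamma\cdot F-F).
\end{equation}

\noindent{\it Proof of the claim.} Otherwise there are $F_n\in\cH_{\xi_n}$ with $\mathcal N(F_n)=1\leqslant\mathcal D(F_n)$ and $\mathcal N(\gamma\cdot F_n-F_n)\to0$ for all $\gamma$. Each compact subset of $Q$ is covered by finitely many $\Gamma$-translates of $K$, so $(F_n)$ is almost invariant. By Lemma \ref{single} it is trivial. The integrand of $\mathcal D$ does not change if both arguments are multiplied on the right by $a\in A$. Averaging over $a\in Z$ shows that $\mathcal D(F_n)\to0$, a contradiction.\hfill$\square$

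\smallskip
Let $f$ be a bounded measurable function on $G$ supported in $s(Q)Y$, where $Y\subset A$ is compact. Put $f_\xi(x)=\int_Af(xa)\overline{\xi(a)}\,\mathrm da$. Then $f_\xi\in\cH_\xi$, and $f\mapsto f_\xi$ commutes with left translations. Apply \eqref{uniform} to $f_\xi$ and integrate over $\xi$. Plancherel's theorem gives
\begin{multline}\label{planch}
\int_{K\times K\times Z\times A}|f(s(q)a)-f(s(q')za)|^2\\
\leqslant\|f\|_{2,s(K)A}^2+\kappa\sum_{\gamma\in S}\|\gamma\cdot f-f\|_{2,s(K)A}^2.
\end{multline}

Now let $(F_n)$ be as in Lemma \ref{seq}(3). Pass to any subsequence along which $|F_n|^2$ converges weak$^*$. The limit is $\Gamma$-invariant, hence a constant $t$. We must show that $t=0$.

For $Y$ of positive measure, put $\theta=|Y|^{-1/2}{\bf 1}_Y\circ\alpha$ and take $f=\theta F_n$ in \eqref{planch}. The functions $F_n(x)\overline{F_n(y)}$ tend to $0$ weak$^*$ on $G\times G$. The cross term on the left is their integral against a fixed $L^1$-function, so it tends to $0$. In the limit we obtain
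\[2t\leqslant t+\kappa\sum_{\gamma\in S}\|\gamma\cdot\theta-\theta\|_{2,s(K)A}^2.\]
We have $\alpha(\gamma^{-1}s(q)a)=\alpha(\gamma^{-1}s(q))\,a$, and the elements $\alpha(\gamma^{-1}s(q))$, for $\gamma\in S$ and $q\in K$, lie in a compact set. So the sum tends to $0$ as $Y$ runs through a F\o lner sequence of the abelian group $A$. Thus $t=0$.\hfill$\blacksquare$

\section{Proofs of Theorems \ref{A} and \ref{B} and of the corollaries}\label{end}

\subsection{Proof of Theorem \ref{B}}
Part (2) follows from Theorems \ref{along}(2) and \ref{product}, together with the last assertion of Lemma \ref{seq}.

For part (1), let $\widetilde G$ be the universal cover of $G$. The preimage $\widetilde\Gamma$ of $\Gamma$ is countable and dense in $\widetilde G$.

Suppose that $G$ is perfect and that $\Gamma\acts\Gss$ has local spectral gap. Since local spectral gap passes to quotients, we may replace $\Gamma<G$ by $\widetilde\Gamma<\widetilde G$. We argue by induction on $\dim\fr$. If $\fr=0$, then $\Gss$ is the quotient of $G$ by its center, and Theorem \ref{extension}(1) applies. Otherwise, let $\mathfrak a\subset\fr$ be a minimal non-zero ideal of $\fg$. It is abelian. As $G$ is simply connected, $A=\exp\mathfrak a$ is a closed normal vector subgroup, and $G/A$ is simply connected. The group $G/A$ is perfect and has the same quotient $\Gss$. By induction, $\Gamma\acts G/A$ has local spectral gap. The action of $G$ on $A$ is irreducible, and if it is trivial then $A$ is central. So Theorem \ref{extension} applies in either case.

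For the converse, it remains to show that local spectral gap fails when $G$ is not perfect. In this case there is a continuous surjective homomorphism $\phi:\widetilde G\to\R$. By Dirichlet's theorem, choose $t_n\to\infty$ such that $e^{it_n\phi(\gamma)}\to1$ for every $\gamma\in\widetilde\Gamma$. Let $s:G\to\widetilde G$ be a Borel section which is smooth near $1$, and put $F_n=e^{it_n\phi\circ s}$. For $\gamma\in\Gamma$ and $x\in G$ we have $s(\gamma^{-1}x)s(x)^{-1}\in\widetilde\Gamma$. Hence $\gamma\cdot F_n-F_n\to0$ pointwise, and $(F_n)$ is almost invariant. Near $1$ the map $\phi\circ s$ is a submersion, so $F_n\to0$ weakly there by the Riemann--Lebesgue lemma. Since $|F_n|=1$, the sequence is not trivial.\hfill$\blacksquare$

\subsection{Proofs of Theorem \ref{A} and Corollary \ref{E}}
Apply Theorems \ref{along}(1) and \ref{product} to the image of $\Gamma$ in $L=\Gss$. They show that $\Gamma\acts\Gss$ has local spectral gap. Theorem \ref{A} now follows from Theorem \ref{B}(1), and Corollary \ref{E} from Theorem \ref{equiv}.\hfill$\blacksquare$

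\subsection{Proof of Corollary \ref{D}}
Let $\widetilde H$ be the universal cover of $H$ and let $\widetilde\Lambda$ be the preimage of $\Lambda$. The derived series of $\widetilde H$ consists of closed connected subgroups. It stabilizes at a non-trivial perfect group $H_1$ with the same simple quotients as $H$. The corresponding term $\Lambda_1$ of the derived series of $\widetilde\Lambda$ is dense in $H_1$. By Theorem \ref{A}, the action $\Lambda_1\acts H_1$ has local spectral gap. Let $\iota:H_1\to G$ be the natural map, so that $\iota(\Lambda_1)\subset\Gamma$.

Let $(F_n)$ be a sequence on $G$ as in Lemma \ref{seq}(3). It suffices to show that a subsequence satisfies $F_n\approx0$. Fix a compact neighborhood $B$ of $1$ in $H_1$. Apply \eqref{lsg} to the function $h\mapsto F_n(\iota(h)x)$ and integrate over $x$ in a compact set $K\subset G$. This gives
\[\int_{B\times B}\|\iota(h)^{-1}\cdot F_n-\iota(h')^{-1}\cdot F_n\|_{2,K}^2\,\mathrm dh\,\mathrm dh'\longrightarrow0.\]
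Pass to a subsequence such that, for almost every $(h,h')$, the integrand tends to $0$ for all $K$.

The set $G_0=\{g\in G:g\cdot F_n\approx F_n\}$ is a subgroup containing $\Gamma$. Its preimage in $H_1$ contains a set of positive measure, hence is open and equal to $H_1$. So $G_0$ contains all $\Gamma$-conjugates of $\iota(H_1)$. Their Lie algebras span a non-zero ideal of $\fg$, and therefore $G_0=G$. If $\varphi\in C_c(G)$ is a probability density, dominated convergence now gives $F_n\approx\varphi*F_n\approx0$.\hfill$\blacksquare$

\end{document}
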